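\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,natbib,a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Rate-optimal regret in adversarial linear Markov decision processes through covariate balancing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In an adversarial linear Markov decision process with bandit feedback, the transitions are unknown, the losses change arbitrarily between episodes, and the learner sees only the losses it incurs. Without a simulator, the best regret known to be attainable in polynomial time over $K$ episodes is of order $K^{3/4}$. We give a polynomial-time algorithm with expected regret $O(H^3\sqrt{dK\log A\log K})$ against any loss sequence fixed in advance, where $H$ is the horizon, $d$ the number of features and $A$ the number of actions. A similar bound holds with high probability, and the dependence on $d$ and $K$ is optimal up to logarithms. For tabular problems with $S$ states, the regret is of order $\sqrt{SAK}$ up to logarithms and powers of $H$, instead of $S\sqrt{AK}$. The algorithm replaces estimated importance weights by weights that balance the features exactly in the sample.
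\end{abstract}

\section{Introduction}

Adversarial Markov decision processes \citep{EKM09} describe repeated interaction with a system whose dynamics are stable but whose costs are not. In each of $K$ episodes, the learner takes $H$ actions and observes the losses along its own trajectory. Its regret is measured against the best single policy in hindsight. When there are too many states to enumerate, the standard model is the linear Markov decision process (MDP) of \cite{JYWJ20}, in which losses and transitions are linear in $d$ known features. Regret of order $\sqrt K$ can be achieved in polynomial time in this model if the losses do not change \citep{JYWJ20}, if the whole loss function is revealed after each episode \citep{SCKM24,CR24}, or if the learner can simulate the transitions for free \citep{NO21,DLWZ23}.

\medskip
When none of these conditions holds, the problem has remained open. The exponent of $K$ attained in polynomial time went from $14/15$ \citep{LWL21} to $8/9$ \citep{DLWZ23}, $6/7$ \citep{SKM23} and $3/4$ \citep{LWZ24}. The last paper also attains $\sqrt K$ with a computationally inefficient method, and leaves open whether an efficient one exists. The difficulty lies in the importance weights. They involve the inverse covariance matrix of the features under the current policy. This matrix has to be estimated from recent episodes, because the policy keeps changing, and the resulting error is paid in every episode. The same difficulty appears with $S$ states and $A$ actions. There the regret bound of \cite{JJLSY20} scales as $S\sqrt{AK}$, the lower bound scales as $\sqrt{SAK}$, and closing this gap is a second open problem.

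\medskip
We settle both problems for loss sequences that are fixed in advance. The starting point is the approach of \cite{BDLT20} to treatment effects. Instead of estimating a propensity score and inverting it, they define the weights by a covariate balancing condition, and they arrange for errors in the weights to affect the final estimate only at second order. We treat each state-action pair as a treated unit and recently visited pairs as its donor pool. The weights reproduce the features of the pair exactly, up to a scalar shrinkage factor.

\medskip
Exact balance has a consequence that drives the whole analysis. If the weights are recomputed each time a donor arrives, the successive errors are uncorrelated, however the losses move. The cumulative loss estimate then has as small a variance as if the covariance matrix were known. Since the policy is a smooth function of this estimate, its error enters the expected regret only through the variance. That variance is in turn controlled by the shrinkage, which we use to drive exploration. The resulting regret is $O(H^3\sqrt{dK\log A\log K})$. The algorithm needs no simulator, no exploratory policy and no bound on the norms of the features, and it never estimates the transitions.

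\medskip
Several ingredients come from earlier work. Our weights are least-squares calibration weights \citep{DS92,Kline11}; see also \cite{IR14}. Adding the query point to the Gram matrix is a device of \cite{Vovk01} and \cite{AW01}, and its analysis through leverage scores appears in \cite{FW02}. Shrinking loss estimates in order to explore is the implicit exploration of \cite{KNVM14}. From \cite{BDLT20} we take balancing and the aim of immunizing against first-step errors. We use neither their $\ell_1$ penalty nor their outcome regression, which cannot be fitted when the losses are arbitrary.

\medskip
The closest algorithmic precedent is due to \cite{SZ23}. For contextual bandits with cross-learning, they work in epochs, use rejection sampling to imitate a frozen policy, and compare the learner with an idealized one inside each epoch. We use all three ideas. We also run exponential weights at each state, as in \cite{EKM09} and \cite{SERM20}, and we offset the local variance by a bonus that is passed to earlier steps, as in \cite{LWL21}. Our bonus is a discount on future losses, close to the contraction of \cite{CR24}. To our knowledge, the sequential balancing estimator and the regret bounds are new. Our comparisons are with the best results known to us, the most recent of which date from 2025.

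\medskip
Section \ref{sec:setup} describes the model and the weights. Section \ref{sec:alg} gives the algorithm and its regret. Section \ref{sec:app} specializes the result to tabular MDPs and to contextual bandits, and Section \ref{sec:concl} lists what remains open. The Appendix contains the running time and the proofs.

\section{Balancing Weights and Drifting Outcomes}\label{sec:setup}

The state space is a standard Borel space, and there are $A\ge2$ actions. A policy $\pi$ specifies a distribution $\pi_h(\cdot|s)$ over actions for each step $h\le H$ and state $s$. In episode $k\le K$, the learner chooses a policy $\pi_k$, and the first state $s_1$ is drawn from a fixed unknown law. At step $h$, the learner draws $a_h\sim\pi_{k,h}(\cdot|s_h)$ and observes a loss $\tilde\ell_h\in[0,1]$. Given the past, the law of this loss depends only on $(k,h,s_h,a_h)$, and its mean is $\ell_{k,h}(s_h,a_h)$. The next state is drawn from an unknown kernel $P_h(\cdot|s_h,a_h)$.

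\medskip
We write $\E^\pi$ for integration over a fresh trajectory generated by $\pi$, with everything else held fixed. The regret against a policy $\pi^*$ is
$$
\Reg(\pi^*)=\sum_{k=1}^K\big(V_k(\pi_k)-V_k(\pi^*)\big),\qquad V_k(\pi)=\E^\pi\sum_{h=1}^H\ell_{k,h}(s_h,a_h).
$$
We make two assumptions.

\begin{assumption}[Linearity]\label{ass:lin}
There are known measurable maps $\phi_h(s,a)\in\R^d$, with first coordinate equal to 1, such that each $\ell_{k,h}$ is a linear function of $\phi_h$. For every bounded measurable $f$, so is $P_hf(s,a):=\int f(s')P_h(ds'|s,a)$.
\end{assumption}

\begin{assumption}[Oblivious Losses]\label{ass:obl}
The laws of the losses in all episodes are fixed before the first episode.
\end{assumption}

Every linear MDP satisfies Assumption \ref{ass:lin} once an intercept is added to its features. Assumption \ref{ass:obl} places no restriction on how fast the losses vary. The comparator $\pi^*$ may depend on the entire sequence $(\ell_{k,h})$, so it may be the best policy in hindsight.

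\medskip
The estimation problem at a given step is the following. We hold donors $z_1,\dots,z_n\in\R^d$ with outcomes satisfying $\E[y_i|z_i]=z_i^Tw_i$, where $w_i$ changes arbitrarily with $i$. For a target $x\in\R^d$, we want to estimate $\sum_ix^Tw_i$. We define weights $\alpha_{n,1},\dots,\alpha_{n,n}$ and a scalar $b_n$, called the slack, as the solution of
\begin{equation}\label{eq:bal}
\min_{\alpha\in\R^n,\,b\in\R}\ \sum_{i=1}^n\alpha_i^2+b^2\quad\text{subject to}\quad\sum_{i=1}^n\alpha_iz_i=(1-b)x .
\end{equation}
The program is always feasible, since one can take $\alpha=0$ and $b=1$. Any imbalance is a multiple of $x$ itself. This will give the bias a known sign.

\begin{lemma}\label{lem:weights}
Let $\Sigma=xx^T+\sum_{i\le n}z_iz_i^T$, with pseudo-inverse $\Sigma^+$. Then $\alpha_{n,i}=z_i^T\Sigma^+x$ and $b_n=x^T\Sigma^+x$. Moreover:
\begin{itemize}
\item[(i)] $\sum_i\alpha_{n,i}^2\le b_n$ and $0\le b_{n+1}\le b_n\le1$;
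\item[(ii)] if $x,z_1,\dots,z_n$ are i.i.d., then $\E b_n\le d/(n+1)$.
\end{itemize}
\end{lemma}

To see this, let $\mathbf Z$ be the matrix with columns $z_1,\dots,z_n,x$. The constraint reads $\mathbf Z(\alpha^T,b)^T=x$. Its solution of least norm is $\mathbf Z^T\Sigma^+x$, whose squared norm is $x^T\Sigma^+x=b_n$. Hence $b_n$ is also the optimal value of \eqref{eq:bal}. This value is at most 1 and cannot increase when a donor is added, which gives (i). For (ii), $b_n$ is one of the $n+1$ identically distributed diagonal entries of $\mathbf Z^T\Sigma^+\mathbf Z$, a projection of rank at most $d$.

\medskip
The balancing condition makes the weights doubly robust. With $\bar w=n^{-1}\sum_iw_i$, it implies
$$
\sum_{i=1}^n\alpha_{n,i}z_i^Tw_i-(1-b_n)x^T\bar w=\sum_{i=1}^n\Big(\alpha_{n,i}z_i-\frac{1-b_n}{n}\,x\Big)^T(w_i-\bar w).
$$
The right side is zero if the $w_i$ are all equal, whatever the donors. It has mean zero if the donors are exchangeable, whatever the $w_i$. The adversary rules out the first case, so our algorithm will enforce the second.

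\medskip
We use a sequential version of this estimator, in which each outcome keeps the weight it received on arrival:
\begin{equation}\label{eq:est}
\hat C_n=\sum_{i=1}^ni\,\alpha_{i,i}\,y_i,\qquad \hat C_0=0 .
\end{equation}

\begin{theorem}[Sequential Balancing]\label{thm:seq}
Let $(z_i,y_i)_{i\le n}$ be independent, with the $z_i$ identically distributed, $y_i\in[0,B]$ and $\E[y_i|z_i]=z_i^Tw_i$ for fixed vectors $w_i$. Fix $x$ such that $q_i:=x^Tw_i\in[0,B]$ for all $i$, and let $\beta_i=\E b_i$. Then
$$
\E\hat C_n=\sum_{i=1}^n(1-\beta_i)q_i,\qquad \mathrm{Var}(\hat C_n)\le4nB^2\sum_{i=1}^n\beta_i .
$$
\end{theorem}

Nothing is assumed about the law of the donors. The estimate is biased downwards, and the same numbers $\beta_i$ control its bias and its variance. For a target drawn from the donors' law, $\beta_i$ is at most $d/(i+1)$ on average.

\section{A Balancing Alternative to Importance Weighting}\label{sec:alg}

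For $c>0$, let $[u]_c=\max(-c,\min(u,c))$. The algorithm has one tuning parameter, an integer $m\ge1$. We set
\begin{equation}\label{eq:par}
B=3H,\qquad\tau=\frac1{24B},\qquad\eta=\frac{\tau}{2mB},\qquad\rho=\frac1{2H},\qquad L=mH=\frac m{2\rho}.
\end{equation}

\subsection{Learning with one step per episode}

To explain the construction, suppose first that $H=1$. Theorem \ref{thm:seq} needs identically distributed donors, whereas the policy must be updated continually. We therefore split time into epochs of $L$ episodes and fix a reference policy $\nu$ in each. The learner plays $\nu$ tilted by $\exp(-[\eta\hat C]_\tau)$, where $\hat C$ is computed from the donors of the current epoch. Clipping keeps this policy within a constant factor of $\nu$. Rejection sampling then turns a constant fraction of the observations into exact draws from $\nu$, and only these become donors.

\medskip
A term of \eqref{eq:est} is not unbiased given the past, so the usual analysis of exponential weights does not apply. We compare the learner instead with an ideal one that uses $\E\hat C$ in place of $\hat C$. In a Taylor expansion of the difference, the linear term in $\hat C-\E\hat C$ has mean zero. In this sense the policy is immunized against the errors in the weights.

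\subsection{Learning with several steps per episode}

Two more problems arise when $H>1$. First, the comparator may visit states that the donors cover poorly. We address this by discounting all further losses by one minus the slack, which draws the learner towards such states. We also add a constant to each loss, so that discounting always brings a strict gain. Second, the coefficients $w_i$ at step $h$ depend on the policy at later steps, and hence on the data. We address this by assigning each episode to at most one step.

\medskip
The first reference policy is uniform. Each epoch starts with $H$ empty donor pools, one per step, each holding at most $m$ pairs $(z,y)$. The last epoch may be shorter than $L$. Episode $k$ proceeds as follows.

\begin{enumerate}
\item \textit{(Balancing step.)} Let $\hat C_{k,h}(s,a)$ and $\hat b_{k,h}(s,a)$ be the estimate \eqref{eq:est} and the slack for the target $\phi_h(s,a)$, computed from the current content of pool $h$. If that pool is full, set $\hat b_{k,h}=1$ instead.

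\item \textit{(Playing step.)} Generate a trajectory with the policy
\begin{equation}\label{eq:pol}
\pi_{k,h}(a|s)\propto\nu_h(a|s)\exp\big(-[\eta\hat C_{k,h}(s,a)]_\tau\big).
\end{equation}
Compute $Y_H=1+\tilde\ell_H$ and, for $h<H$,
$$
Y_h=1+\tilde\ell_h+\big(1-\hat b_{k,h+1}(s_{h+1},a_{h+1})\big)(1+Y_{h+1}).
$$

\item \textit{(Sampling step.)} Draw $t$ uniformly from $\{1,\dots,H\}$. With probability
\begin{equation}\label{eq:acc}
\frac12\prod_{h=1}^t\frac{\nu_h(a_h|s_h)}{\pi_{k,h}(a_h|s_h)},
\end{equation}
give the episode the label $T_k=t$ and offer the pair $(\phi_t(s_t,a_t),Y_t)$ to pool $t$, which stores it unless it is full. Otherwise set $T_k=0$.
\end{enumerate}
At the end of the epoch, let $\hat C_h(s,a)$ be computed from the final content of pool $h$. The next reference policy is
\begin{equation}\label{eq:upd}
\nu_h^+(a|s)\propto\nu_h(a|s)\exp\big(-[\eta\hat C_h(s,a)]_1\big).
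\end{equation}
Each ratio in \eqref{eq:acc} lies in $[e^{-2\tau},e^{2\tau}]$ and $e^{2\tau H}\le2$, so \eqref{eq:acc} is a probability. All functions of $s$ are evaluated only at visited states. Appendix \ref{app:comp} shows that the total number of arithmetic operations is $O(AK(K+H)d^3)$.

\subsection{Regret Properties}

We write $a\lesssim b$ if $a\le cb$ for an absolute constant $c$. Our main result is the following.

\begin{theorem}[Regret of the Balancing Algorithm]\label{thm:main}
Let Assumptions \ref{ass:lin} and \ref{ass:obl} hold, and let $\pi^*$ be any policy.
\begin{itemize}
\item[(i)] If $m=\lceil H^{-1}\sqrt{dK\log(eK)/\log A}\,\rceil$, then
$$\E\,\Reg(\pi^*)\lesssim H^3\sqrt{dK\log(eK)\log A}.$$
\item[(ii)] If $\delta\in(0,1)$ and $m=\lceil H^{-1}\sqrt{dK\log(eK)/\log(A/\delta)}\,\rceil$, then with probability at least $1-\delta$,
$$\Reg(\pi^*)\lesssim H^3\sqrt{dK\log(eK)\log(A/\delta)}.$$
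\end{itemize}
\end{theorem}

The proof, in Appendix \ref{app:main}, rests on two facts about a single epoch. To state them, set $U_{k,H+1}=0$ and define
\begin{equation}\label{eq:QU}
Q_{k,h}=1+\ell_{k,h}+P_hU_{k,h+1},\qquad
U_{k,h}(s)=\sum_a\pi_{k,h}(a|s)\big(1-\hat b_{k,h}(s,a)\big)\big(1+Q_{k,h}(s,a)\big).
\end{equation}
By backward induction, $Q_{k,h}(s_h,a_h)$ is the mean of $Y_h$ given everything up to the choice of $a_h$, and both $Q_{k,h}$ and $Y_h$ lie in $[1,B-1]$. By Assumption \ref{ass:lin}, $Q_{k,h}=\phi_h^Tw_{k,h}$ for a unique $w_{k,h}$ in the span of the features. The first fact is that Theorem \ref{thm:seq} applies to each pool.

\begin{lemma}\label{lem:pools}
Let Assumptions \ref{ass:lin} and \ref{ass:obl} hold. Fix an epoch and condition on the earlier epochs. Let $\mu_h$ be the law of $\phi_h(s_h,a_h)$ under $\nu$. Let $\F_h$ be generated by all labels of the epoch and by all pairs offered during it to pools $h+1,\dots,H$.
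\begin{itemize}
\item[(i)] $T_k$ is independent of the earlier episodes, and $P(T_k=h)=\rho$ for $1\le h\le H$.
\item[(ii)] Each $w_{k,h}$ of the epoch is $\F_h$-measurable. Given $\F_h$, the pairs offered to pool $h$ are independent. The pair $(z,y)$ offered in episode $k$ has $z\sim\mu_h$ and $\E[y|z,\F_h]=z^Tw_{k,h}$.
\end{itemize}
\end{lemma}

The second fact concerns the local regret
$$G_{k,h}(s,a)=U_{k,h}(s)-1-Q_{k,h}(s,a).$$
Its sum over an epoch is accounted for by the change in the reference policy. This holds at every state, including those the learner almost never visits.

\begin{theorem}[One Epoch at One State]\label{thm:local}
In the setting of Lemma \ref{lem:pools}, fix $(h,s,a)$ and let
$$
X_h(s,a)=\sum_{k}G_{k,h}(s,a)-\frac1{\rho\eta}\log\frac{\nu_h^+(a|s)}{\nu_h(a|s)},
$$
where $k$ ranges over the epoch. There is a random variable $X'_h(s,a)\ge X_h(s,a)-H$ such that $\sigma_h(s,a):=-\E X'_h(s,a)$ is non-negative and
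$$
|X'_h(s,a)|\lesssim mH^3,\qquad\E X'_h(s,a)^2\lesssim mH^3\big(\sigma_h(s,a)+H\big).
$$
\end{theorem}

\begin{remark}\label{rem:lower}
For $d\ge2$, $A\le2^d$ and $K\ge d^2$, every algorithm has expected regret $\gtrsim\sqrt{dK\log A}$ on some instance. This bound is standard, and Lemma \ref{lem:lower} recalls its proof. In this range, for fixed $H$, Theorem \ref{thm:main} is therefore optimal up to a factor $\sqrt{\log(eK)}$.
\end{remark}

\begin{remark}
Assumption \ref{ass:obl} is essential for Lemma \ref{lem:pools}(ii). An adversary that reacts to the trajectories within an epoch could make $w_{k,h}$ depend on the donors of pool $h$. Our results do not cover this case.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Tabular Markov Decision Processes}

Suppose that there are $S$ states at each step, with arbitrary transitions and losses. Assumption \ref{ass:lin} holds with $d=SA+1$, taking as features the intercept and the indicators of the state-action pairs. Under Assumption \ref{ass:obl}, Theorem \ref{thm:main} gives
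$$
\Reg(\pi^*)\lesssim H^3\sqrt{SAK\log(eK)\log(A/\delta)}
$$
with probability at least $1-\delta$. In this notation and up to logarithms, the bound of \cite{JJLSY20} is $H^2S\sqrt{AK}$, and the lower bound is of order $\sqrt{H^3SAK}$ \citep{DMKV21}. Our bound thus has the optimal dependence on $S$, $A$ and $K$, and it is the smaller of the two upper bounds when $S$ is large compared with $H^2$. The order $\sqrt{SAK}$ was previously known with known transitions \citep{ZN13}, and with oblivious losses that are fully revealed after each episode \citep{TCS25}.

\subsection{Linear Contextual Bandits}

When $H=1$, the state is a context drawn independently in each round from an unknown law. This is the adversarial linear contextual bandit of \cite{NO20}, without access to a simulator of the contexts. Up to logarithms, the regret previously attained in polynomial time is $d^2\sqrt K$ \citep{LWZ23} and $\min\{d^2\sqrt K,\sqrt{d^3K\log A}\}$ \citep{EMOW25}. Under Assumption \ref{ass:obl}, Theorem \ref{thm:main} gives expected regret $\lesssim\sqrt{dK\log(eK)\log A}$. By Remark \ref{rem:lower}, not knowing the law of the contexts therefore costs at most a factor $\sqrt{\log(eK)}$. Our running time is linear in $A$, whereas the method of \cite{EMOW25} also handles exponentially large action sets that have a compact description.

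\section{Conclusion}\label{sec:concl}

Weights that balance the features exactly allow a learner to estimate arbitrarily changing losses without knowing the law of its own observations. This yields a polynomial-time algorithm for adversarial linear MDPs with bandit feedback whose regret is optimal in $d$ and $K$ up to logarithms. It also gives the optimal dependence on the number of states in the tabular case.

\medskip
Three questions remain. We have not determined the optimal power of $H$. We do not know whether the same rates hold against an adaptive adversary. Finally, our policies are not log-linear in the features, so a running time independent of $A$ would require a further idea.

\begin{thebibliography}{99}\small

\bibitem[Azoury and Warmuth(2001)]{AW01} Azoury, K. and Warmuth, M. (2001). Relative loss bounds for on-line density estimation with the exponential family of distributions. \emph{Machine Learning} 43.

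\bibitem[Bl\'ehaut et~al.(2020)]{BDLT20} Bl\'ehaut, M., D'Haultf\oe{}uille, X., L'Hour, J. and Tsybakov, A. (2020). An alternative to synthetic control for models with many covariates under sparsity. arXiv:2005.12225.

\bibitem[Cassel and Rosenberg(2024)]{CR24} Cassel, A. and Rosenberg, A. (2024). Warm-up free policy optimization: improved regret in linear Markov decision processes. \emph{NeurIPS}.

\bibitem[Dai et~al.(2023)]{DLWZ23} Dai, Y., Luo, H., Wei, C.-Y. and Zimmert, J. (2023). Refined regret for adversarial MDPs with linear function approximation. \emph{ICML}.

\bibitem[Deville and S\"arndal(1992)]{DS92} Deville, J.-C. and S\"arndal, C.-E. (1992). Calibration estimators in survey sampling. \emph{Journal of the American Statistical Association} 87.

\bibitem[Domingues et~al.(2021)]{DMKV21} Domingues, O., M\'enard, P., Kaufmann, E. and Valko, M. (2021). Episodic reinforcement learning in finite MDPs: minimax lower bounds revisited. \emph{ALT}.

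\bibitem[Even-Dar et~al.(2009)]{EKM09} Even-Dar, E., Kakade, S. and Mansour, Y. (2009). Online Markov decision processes. \emph{Mathematics of Operations Research} 34.

\bibitem[Forster and Warmuth(2002)]{FW02} Forster, J. and Warmuth, M. (2002). Relative expected instantaneous loss bounds. \emph{Journal of Computer and System Sciences} 64.

\bibitem[Imai and Ratkovic(2014)]{IR14} Imai, K. and Ratkovic, M. (2014). Covariate balancing propensity score. \emph{Journal of the Royal Statistical Society B} 76.

\bibitem[Jin et~al.(2020a)]{JJLSY20} Jin, C., Jin, T., Luo, H., Sra, S. and Yu, T. (2020a). Learning adversarial Markov decision processes with bandit feedback and unknown transition. \emph{ICML}.

\bibitem[Jin et~al.(2020b)]{JYWJ20} Jin, C., Yang, Z., Wang, Z. and Jordan, M. (2020b). Provably efficient reinforcement learning with linear function approximation. \emph{COLT}.

\bibitem[Kline(2011)]{Kline11} Kline, P. (2011). Oaxaca-Blinder as a reweighting estimator. \emph{American Economic Review} 101.

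\bibitem[Koc\'ak et~al.(2014)]{KNVM14} Koc\'ak, T., Neu, G., Valko, M. and Munos, R. (2014). Efficient learning by implicit exploration in bandit problems with side observations. \emph{NeurIPS}.

\bibitem[Liu et~al.(2023)]{LWZ23} Liu, H., Wei, C.-Y. and Zimmert, J. (2023). Bypassing the simulator: near-optimal adversarial linear contextual bandits. \emph{NeurIPS}.

\bibitem[Liu et~al.(2024)]{LWZ24} Liu, H., Wei, C.-Y. and Zimmert, J. (2024). Towards optimal regret in adversarial linear MDPs with bandit feedback. \emph{ICLR}.

\bibitem[Luo et~al.(2021)]{LWL21} Luo, H., Wei, C.-Y. and Lee, C.-W. (2021). Policy optimization in adversarial MDPs: improved exploration via dilated bonuses. \emph{NeurIPS}.

\bibitem[Neu and Olkhovskaya(2020)]{NO20} Neu, G. and Olkhovskaya, J. (2020). Efficient and robust algorithms for adversarial linear contextual bandits. \emph{COLT}.

\bibitem[Neu and Olkhovskaya(2021)]{NO21} Neu, G. and Olkhovskaya, J. (2021). Online learning in MDPs with linear function approximation and bandit feedback. \emph{NeurIPS}.

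\bibitem[Schneider and Zimmert(2023)]{SZ23} Schneider, J. and Zimmert, J. (2023). Optimal cross-learning for contextual bandits with unknown context distributions. \emph{NeurIPS}.

\bibitem[Shani et~al.(2020)]{SERM20} Shani, L., Efroni, Y., Rosenberg, A. and Mannor, S. (2020). Optimistic policy optimization with bandit feedback. \emph{ICML}.

\bibitem[Sherman et~al.(2023)]{SKM23} Sherman, U., Koren, T. and Mansour, Y. (2023). Improved regret for efficient online reinforcement learning with linear function approximation. \emph{ICML}.

\bibitem[Sherman et~al.(2024)]{SCKM24} Sherman, U., Cohen, A., Koren, T. and Mansour, Y. (2024). Rate-optimal policy optimization for linear Markov decision processes. \emph{ICML}.

\bibitem[Tiapkin et~al.(2025)]{TCS25} Tiapkin, D., Chzhen, E. and Stoltz, G. (2025). Narrowing the gap between adversarial and stochastic MDPs via policy optimization. \emph{AISTATS}.

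\bibitem[van Erven et~al.(2025)]{EMOW25} van Erven, T., Mayo, J., Olkhovskaya, J. and Wei, C.-Y. (2025). An improved algorithm for adversarial linear contextual bandits via reduction. \emph{NeurIPS}.

\bibitem[Vovk(2001)]{Vovk01} Vovk, V. (2001). Competitive on-line statistics. \emph{International Statistical Review} 69.

\bibitem[Zimin and Neu(2013)]{ZN13} Zimin, A. and Neu, G. (2013). Online learning in episodic Markovian decision processes by relative entropy policy search. \emph{NeurIPS}.

\end{thebibliography}

\appendix

\section{Computation of the Policies}\label{app:comp}

We keep all pools of all epochs, together with their partial Gram matrices $\sum_{l\le i}z_lz_l^T$. They contain at most $K$ pairs in total. By \eqref{eq:pol} and \eqref{eq:upd}, $\log\pi_{k,h}(a|s)$ is, up to normalization, a sum of clipped estimates, one for each epoch so far. Evaluating them at $(s,a)$ takes one $d\times d$ pseudo-inverse for each pair stored for step $h$, and the slack takes one more. In one episode this is done for $A$ actions at one state per step, which costs $O(A(K+H)d^3)$ operations. We count exact real arithmetic, exponentials and random draws at unit cost. The number of states plays no role.

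\section{Proofs}

\subsection{Proof of Theorem \ref{thm:seq}}

Define
$$
\xi_i=i\alpha_{i,i}y_i-(1-b_i)q_i,\qquad
\zeta_i=\E[\xi_i|z_1,\dots,z_n]=i\alpha_{i,i}z_i^Tw_i-(1-b_i)q_i .
$$
These variables are bounded, since $|\alpha_{i,i}|\le1$. Exchanging $z_l$ and $z_i$, for $l\le i$, leaves $b_i$ unchanged and turns $\zeta_i$ into $i\alpha_{i,l}z_l^Tw_i-(1-b_i)q_i$. The average of these $i$ expressions is
$$
\Big(\sum_{l\le i}\alpha_{i,l}z_l-(1-b_i)x\Big)^Tw_i=0
$$
by the balancing condition. Since the $z_l$ are i.i.d., it follows that
\begin{equation}\label{eq:orth}
\E[\zeta_if(z_1,\dots,z_n)]=0\quad\text{for every bounded $f$ that is symmetric in }z_1,\dots,z_i .
\end{equation}

We use \eqref{eq:orth} three times. With $f=1$ it gives $\E\xi_i=0$, and hence the formula for $\E\hat C_n$. For $j>i$, the variable $\zeta_j$ is symmetric in $z_1,\dots,z_i$, and the outcomes are independent given the donors. Therefore $\E[\xi_i\xi_j]=\E[\zeta_i\zeta_j]=0$. With $f=(1-b_i)q_i$, it shows that $\xi_i$ is orthogonal to $(1-b_i)q_i$. By exchangeability and Lemma \ref{lem:weights}(i), we thus have
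$$
\E\xi_i^2\le\E(i\alpha_{i,i}y_i)^2\le iB^2\,\E\sum_{l\le i}\alpha_{i,l}^2\le iB^2\beta_i .
$$
Finally, $\hat C_n-\sum_iq_i=\sum_i\xi_i-\sum_ib_iq_i$ and $(\sum_ib_iq_i)^2\le nB^2\sum_ib_i$. Hence
$$
\mathrm{Var}(\hat C_n)\le2\sum_i\E\xi_i^2+2nB^2\sum_i\beta_i\le4nB^2\sum_i\beta_i .
$$
\hfill$\square$

\subsection{Proof of Lemma \ref{lem:pools}}

Condition on the episodes before $k$. The product in \eqref{eq:acc} is the likelihood ratio of $\nu$ to $\pi_k$ for the trajectory up to the action at step $t$. Hence, for every bounded $f$,
\begin{equation}\label{eq:kernel}
\E\big[\mathbb I(T_k=h)f(\phi_h(s_h,a_h),Y_h)\big]=\rho\int f\,d\kappa_{k,h},
\end{equation}
where $\kappa_{k,h}$ is the law of $(\phi_h(s_h,a_h),Y_h)$ when $\nu$ is followed at steps $1,\dots,h$ and $\pi_k$ afterwards. Taking $f=1$ proves (i).

\medskip
Under $\kappa_{k,h}$, the pair $(z,y)$ has $z\sim\mu_h$ and $\E[y|z]=z^Tw_{k,h}$. By Assumption \ref{ass:obl}, $\kappa_{k,h}$ and $w_{k,h}$ depend on the current epoch only through $\pi_{k,h'}$ and $\hat b_{k,h'}$ for $h'>h$. They are therefore functions of the pairs offered before episode $k$ to pools $h+1,\dots,H$.

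\medskip
By \eqref{eq:kernel}, the joint law of the labels and offered pairs is the law of the i.i.d.\ labels multiplied by the kernels $\kappa_{k,T_k}$, over the episodes with $T_k\ne0$. Each kernel depends only on pairs with a strictly larger label. The same joint law is thus obtained by drawing all labels first, then all pairs with label $H$, then all pairs with label $H-1$, and so on. In this order, the variables drawn before the pairs with label $h$ are those that generate $\F_h$. These pairs are then drawn independently from the kernels $\kappa_{k,h}$, which proves (ii).
\hfill$\square$

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}

We first split the regret into local regrets and a cost of exploration (Step 1), and we bound that cost (Step 2). We then sum over epochs using Theorem \ref{thm:local}, in expectation (Step 3) and with high probability (Step 4).

\subsubsection*{Step 1: Decomposition of the regret}

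For any policy $\pi$, the definition of $Q_{k,h}$ in \eqref{eq:QU} gives the telescoping identity
$$
\sum_h\E^\pi G_{k,h}(s_h,a_h)=\E^\pi U_{k,1}(s_1)-2H-V_k(\pi).
$$
The first term on the right does not depend on $\pi$. For $\pi=\pi_k$, the definition of $U_{k,h}$ gives
$$\E^{\pi_k}G_{k,h}=-\E^{\pi_k}\big[\hat b_{k,h}(1+Q_{k,h})\big]\ge-B\,\E^{\pi_k}\hat b_{k,h},$$
where all functions are evaluated at $(s_h,a_h)$. Subtracting the identities for $\pi^*$ and $\pi_k$, we get
\begin{equation}\label{eq:dec}
V_k(\pi_k)-V_k(\pi^*)\le\sum_h\E^{\pi^*}G_{k,h}+B\sum_h\E^{\pi_k}\hat b_{k,h}.
\end{equation}

There are $J=\lceil K/(mH)\rceil$ epochs. For epoch $j$, define
$$
\Lambda_j=B\sum_{k\text{ in epoch }j}\ \sum_h\E^{\pi_k}\hat b_{k,h},\qquad Z_j=\sum_h\E^{\pi^*}X'_h(s_h,a_h),
$$
with $X'_h$ given by Theorem \ref{thm:local} for that epoch. For each $(h,s,a)$, the terms $\log(\nu_h^+(a|s)/\nu_h(a|s))$ telescope over the epochs. Their sum is at most $\log A$, because the first reference policy is uniform. Since $1/(\rho\eta)=864\,mH^3$, summing \eqref{eq:dec} yields
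\begin{equation}\label{eq:path}
\Reg(\pi^*)\le864\,mH^4\log A+\sum_{j=1}^J(\Lambda_j+Z_j+H^2).
\end{equation}

\subsubsection*{Step 2: Cost of exploration}

Write $\E_j$ for the expectation given the epochs before $j$. Consider the $i$th episode of epoch $j$, and call it $k$. Let $n$ be the number of pairs offered to pool $h$ earlier in the epoch. By Lemma \ref{lem:pools}(i), $n$ is binomial with parameters $i-1$ and $\rho$, so $\E_j[1/(n+1)]\le1/(\rho i)$. Its mean and variance are at most $\rho L=m/2$. By Chebyshev's inequality, the pool is therefore full with probability at most $2/m$.

\medskip
The law of $(s_h,a_h)$ under $\pi_k$ is at most $e^{2\tau H}\le2$ times its law under $\nu$. Given the labels, the donors are i.i.d.\ with law $\mu_h$. Lemma \ref{lem:weights}(ii) now gives
$$
\E_j\big[\E^{\pi_k}\hat b_{k,h}\big]\le2\,\E_j\Big[\frac d{n+1}\Big]+\frac2m\le\frac{4dH}i+\frac2m .
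$$
Summing over $i\le\min(L,K)$ and over $h$, we obtain
\begin{equation}\label{eq:Lam}
\E_j\Lambda_j\le BH\big(4dH\log(eK)+2H\big)\le18\,dH^3\log(eK).
\end{equation}
We also have $0\le\Lambda_j\le BHL=3mH^3$.

\subsubsection*{Step 3: Bound in expectation}

Theorem \ref{thm:local} gives $\E_jZ_j\le0$. By \eqref{eq:path} and \eqref{eq:Lam}, the expected regret is at most an absolute constant times
\begin{equation}\label{eq:gen}
mH^4\iota+dH^3\log(eK)\Big(1+\frac K{mH}\Big),
\end{equation}
with $\iota=\log A$. Let $r=H^3\sqrt{dK\iota\log(eK)}$. For $m=\lceil H^{-1}\sqrt{dK\log(eK)/\iota}\,\rceil$, expression \eqref{eq:gen} is at most $2r+H^4\iota+dH^3\log(eK)$. If $K\ge H^4d\iota\log(eK)$, then $r\ge H^5d\iota\log(eK)$, and the last two terms are $\lesssim r$ because $\iota\ge\log2$. Otherwise, $\Reg(\pi^*)\le HK\le r$. This proves (i).

\subsubsection*{Step 4: Bound with high probability}

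Let $\bar\sigma_j=-\E_jZ_j=\sum_h\E^{\pi^*}\sigma_h(s_h,a_h)$. By Theorem \ref{thm:local} and the Cauchy--Schwarz inequality, there is an absolute constant $c_0\ge3$ such that, with $R=c_0mH^4$,
$$
|Z_j|\le R,\qquad\E_jZ_j^2\le R(\bar\sigma_j+H^2).
$$
We have $e^u\le1+u+u^2$ on $[-1,1]$ and $e^u\le1+2u$ on $[0,1]$. Hence
$$
\E_je^{Z_j/R}\le e^{H^2/R},\qquad\E_je^{\Lambda_j/R}\le e^{36\,dH^3\log(eK)/R}.
$$
We iterate each bound over the epochs and apply Markov's inequality. With probability at least $1-\delta$,
$$
\sum_{j=1}^J(\Lambda_j+Z_j)\le37\,JdH^3\log(eK)+2R\log(2/\delta).
$$
On this event, \eqref{eq:path} is at most an absolute constant times \eqref{eq:gen} with $\iota=\log(A/\delta)$. The computation of Step 3 then proves (ii).
\hfill$\square$

\subsection{Proof of Theorem \ref{thm:local}}

We call the fixed action $a^*$ and drop $h$ and $s$ from the notation. Thus $\F=\F_h$, and $\nu$, $\pi_k$, $Q_k$, $\hat b_k$ are vectors indexed by actions. Products, absolute values and inequalities between vectors are taken coordinate by coordinate. For $u\in\R^A$, let
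$$
p(u)=\frac{\nu e^{-u}}{\ip{\nu}{e^{-u}}},\qquad\Psi(u)=-\log\ip{\nu}{e^{-u}}.
$$

Let $n_k$ be the size of pool $h$ before episode $k$, and call the episode open if $n_k<m$. Let $k_1<\dots<k_N$ be the open episodes with label $h$. These are the episodes whose pairs are stored, and $N\le m$. Put $q_i=Q_{k_i}$. All these quantities are $\F$-measurable.

\medskip
For $i\ge0$, let $\beta_i(a)$ be the expected slack of the target $\phi_h(s,a)$ with $i$ independent donors from $\mu_h$. These numbers are non-random given the earlier epochs, and they are non-increasing in $i$. For $n\le N$, let $\hat C_n$ be the vector of estimates based on the first $n$ stored pairs. Define
$$
C_n=\sum_{i\le n}(1-\beta_i)q_i,\qquad p_n=p(\eta C_n),\qquad
\Gamma=\sum_{i\le N}\ip{\nu}{\beta_i},\qquad\Gamma^*=\sum_{i\le N}\beta_i(a^*).
$$
The vector $p_n$ is the policy of the ideal learner.

\subsubsection*{Step 1: Moments of the clipped estimates}

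By Lemma \ref{lem:pools}, Theorem \ref{thm:seq} applies conditionally on $\F$. Since $4\eta^2B^2m=\tau^2/m$, it gives, for all $n\le N$,
$$
\E[\hat C_n|\F]=C_n,\qquad\E[\eta^2(\hat C_n-C_n)^2|\F]\le v:=\frac{\tau^2}m\sum_{i\le N}\beta_i=\frac\eta{12}\sum_{i\le N}\beta_i .
$$
For $c\in\{\tau,1\}$, let $D_n^c=[\eta\hat C_n]_c-\eta C_n$ and $e_n=\eta(\hat C_n-C_n)$. We have $0\le\eta C_n\le\eta mB=\tau/2\le c/2$. It follows that $|D_n^c|\le|e_n|$ and $|D_n^c-e_n|\le(|e_n|-c/2)_+\le e_n^2/(2c)$. Therefore
\begin{equation}\label{eq:D}
\E[(D_n^c)^2|\F]\le v,\qquad\big|\E[D_n^c|\F]\big|\le\frac v{2c}.
\end{equation}

\subsubsection*{Step 2: Comparison with the ideal learner}

Let $k$ be open and write $n=n_k$. Then $\pi_k=p(\eta C_n+D_n^\tau)$ and
\begin{equation}\label{eq:G}
G_k(a^*)=\ip{\pi_k}{Q_k}-\ip{\pi_k}{\hat b_k(1+Q_k)}-Q_k(a^*).
\end{equation}
The vectors $Q_k$ and $p_n$ are $\F$-measurable. Lemma \ref{lem:soft}(i)--(ii) and \eqref{eq:D} thus give
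\begin{equation}\label{eq:first}
\E[\ip{\pi_k-p_n}{Q_k}|\F]\le Be^{2\tau}\Big(\frac1{2\tau}+\frac12\Big)\ip{\nu}{v}\le\frac B\tau\ip{\nu}{v}=\frac\Gamma{24m}.
\end{equation}

For the second term of \eqref{eq:G}, Lemma \ref{lem:soft}(i) gives $\pi_k\ge e^{-4\tau}p_n$ and $\frac56p_n\ge\frac34\nu$. We also have $\E[\hat b_k|\F]=\beta_n\ge\beta_{n+1}$ and $e^{-4\tau}(1+Q_k)\ge1+Q_k-4\tau B=Q_k+\frac56$. Hence
\begin{equation}\label{eq:second}
\E[\ip{\pi_k}{\hat b_k(1+Q_k)}|\F]\ge\ip{p_n}{\beta_{n+1}Q_k}+\tfrac34\ip{\nu}{\beta_{n+1}}.
\end{equation}
Define, for open $k$,
$$
g_k=\ip{p_{n_k}}{(1-\beta_{n_k+1})Q_k}-Q_k(a^*)-\tfrac34\ip{\nu}{\beta_{n_k+1}},
$$
and set $g_k=0$ otherwise. If $k$ is not open, then $U_k=0$ and $G_k(a^*)=-1-Q_k(a^*)<0$. Together with \eqref{eq:G}--\eqref{eq:second}, this shows that for every $k$,
\begin{equation}\label{eq:gk}
\E[G_k(a^*)|\F]\le g_k+\frac\Gamma{24m}.
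\end{equation}

The variable $g_k$ is determined by the episodes before $k$, and $|g_k|\le B$. By Lemma \ref{lem:pools}(i),
$$
M=\sum_k\Big(1-\frac{\mathbb I(T_k=h)}\rho\Big)g_k
$$
is a sum of martingale differences, with $\E M=0$ and $\E M^2\le LB^2/\rho$. We now sum \eqref{eq:gk} over at most $L=m/(2\rho)$ episodes and use $\sum_kg_k=M+\rho^{-1}\sum_{i\le N}g_{k_i}$. This gives
\begin{equation}\label{eq:sum}
\E\Big[\sum_kG_k(a^*)\Big|\F\Big]\le M+\frac1\rho\Big(\sum_{i\le N}\ip{p_{i-1}}{(1-\beta_i)q_i}-\sum_{i\le N}q_i(a^*)-\frac{35}{48}\Gamma\Big).
\end{equation}

\subsubsection*{Step 3: Change in the reference policy}

The inequalities $-\log u\ge1-u$ and $e^{-u}\le1-u+u^2/2$, for $u\ge0$, give
$$
\Psi(\eta C_i)-\Psi(\eta C_{i-1})=-\log\ip{p_{i-1}}{e^{-\eta(1-\beta_i)q_i}}\ge\eta\ip{p_{i-1}}{(1-\beta_i)q_i}-\frac{\eta^2B^2}2 .
$$
Let $W=[\eta\hat C_N]_1=\eta C_N+D_N^1$. By Lemma \ref{lem:soft}(iii) with $c=1$, the bound $p_N\le e^{2\tau}\nu$ and \eqref{eq:D},
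$$
\Psi(\eta C_N)\le\E[\Psi(W)|\F]+\frac{e^{2\tau}+e^2}2\ip{\nu}{v}\le\E[\Psi(W)|\F]+\frac{5\eta}{12}\Gamma .
$$
Since $\Psi(0)=0$ and $\eta B^2m/2=1/96$, the last two displays yield
\begin{equation}\label{eq:learner}
\sum_{i\le N}\ip{p_{i-1}}{(1-\beta_i)q_i}\le\frac1\eta\E[\Psi(W)|\F]+\frac5{12}\Gamma+\frac1{96}.
\end{equation}
For the fixed action, \eqref{eq:D} and $q_i\ge1$ give
\begin{equation}\label{eq:comp}
\frac1\eta\E[W(a^*)|\F]\le C_N(a^*)+\frac{\Gamma^*}{24}\le\sum_{i\le N}q_i(a^*)-\frac{23}{24}\Gamma^* .
\end{equation}

By \eqref{eq:upd}, $\Psi(W)-W(a^*)=\log(\nu^+(a^*)/\nu(a^*))$. Write $X=X_h(s,a^*)$. We insert \eqref{eq:learner} and \eqref{eq:comp} in \eqref{eq:sum} and use $\frac{35}{48}-\frac5{12}\ge\frac14$ and $1/(96\rho)\le H$. This gives
$$
\E[X|\F]\le M-\frac{\Gamma+\Gamma^*}{4\rho}+H .
$$
We can therefore take
\begin{equation}\label{eq:Xp}
X'=X-\E[X|\F]+M-\frac{\Gamma+\Gamma^*}{4\rho}.
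\end{equation}
It satisfies $X'\ge X-H$ and $\sigma:=-\E X'=\E(\Gamma+\Gamma^*)/(4\rho)\ge0$.

\subsubsection*{Step 4: Range and second moment}

We have $|G_k|\le B$ and $|\Psi(W)-W(a^*)|\le2$, so $|X|\lesssim mH^3$. In addition, $|M|\le B(L+m/\rho)\lesssim mH^2$ and $0\le(\Gamma+\Gamma^*)/(4\rho)\le mH$. Hence $|X'|\lesssim mH^3$.

\medskip
The last two terms of \eqref{eq:Xp} have second moments at most $LB^2/\rho=18mH^4$ and $mH\sigma$, respectively. It remains to bound $\E\,\mathrm{Var}(X|\F)$. By \eqref{eq:G}, $X$ differs from $X_1-X_2-X_3$ by an $\F$-measurable variable, where
\begin{gather*}
X_1=\sum_{k\text{ open}}\ip{\pi_k-p_{n_k}}{Q_k},\qquad
X_2=\sum_{k\text{ open}}\ip{\pi_k}{\hat b_k(1+Q_k)},\\
X_3=\frac{\Psi(W)-\Psi(\eta C_N)-D_N^1(a^*)}{\rho\eta}.
\end{gather*}
Lemma \ref{lem:soft}(iv), the Cauchy--Schwarz inequality and \eqref{eq:D} give
$$
\E X_1^2\lesssim L^2B^2\,\E\ip{\nu}{v}\lesssim mH\sigma,\qquad
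\E X_3^2\lesssim\frac{\E[\ip{\nu}{v}+v(a^*)]}{\rho^2\eta^2}\lesssim\frac\sigma{\rho\eta}\lesssim mH^3\sigma .
$$
Finally, $0\le X_2\le LB$ and $\pi_k\le2\nu$. Conditioning on $\F$ and then using Lemma \ref{lem:pools}(i), we find
$$
\E X_2\le2B\,\E\sum_{k\text{ open}}\ip{\nu}{\beta_{n_k}}=\frac{2B}\rho\,\E\sum_{i=1}^N\ip{\nu}{\beta_{i-1}}\le\frac{2B}\rho(1+\E\Gamma)\lesssim H(H+\sigma).
$$
Thus $\E X_2^2\lesssim mH^3(H+\sigma)$. Adding these bounds gives $\E X'^2\lesssim mH^3(\sigma+H)$.
\hfill$\square$

\section{Auxiliary Lemmas}

\begin{lemma}[Perturbation of exponential weights]\label{lem:soft}
Let $\nu$ be a probability vector, $p(u)=\nu e^{-u}/\ip{\nu}{e^{-u}}$ and $\Psi(u)=-\log\ip{\nu}{e^{-u}}$. Suppose that $u$ and $u+D$ lie in $[-c,c]^A$. Let $f\in[0,B]^A$ and $\bar f=f-\ip{p(u)}{f}$. Then:
\begin{itemize}
\item[(i)] $e^{-2c}\nu\le p(u)\le e^{2c}\nu$;
\item[(ii)] $\big|\ip{p(u+D)-p(u)}{f}+\ip{p(u)}{\bar fD}\big|\le\frac B2e^{2c}\ip{\nu}{D^2}$;
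\item[(iii)] $\Psi(u+D)\ge\Psi(u)+\ip{p(u)}{D}-\frac12e^{2c}\ip{\nu}{D^2}$;
\item[(iv)] $|\ip{p(u+D)-p(u)}{f}|\le Be^{2c}\ip{\nu}{|D|}$ and $|\Psi(u+D)-\Psi(u)|\le e^{2c}\ip{\nu}{|D|}$.
\end{itemize}
\end{lemma}

\textbf{Proof.} Part (i) is immediate, and it applies to $p(u+tD)$ for all $t\in[0,1]$. Let $\E_t$ denote the mean under $p(u+tD)$. The first two derivatives of $t\mapsto\E_tf$ are
$$-\E_t[(f-\E_tf)D]\quad\text{and}\quad\E_t[(f-\E_tf)(D-\E_tD)^2].$$
Their absolute values are at most $B\,\E_t|D|$ and $B\,\E_tD^2$. The first two derivatives of $t\mapsto\Psi(u+tD)$ are $\E_tD$ and $-\E_t(D-\E_tD)^2$. Parts (ii)--(iv) follow from (i) and Taylor's formula.
\hfill$\square$

\begin{lemma}[Lower bound]\label{lem:lower}
Let $d\ge2$, $K\ge d^2$ and $r=\min(\lfloor\log_2A\rfloor,d-1)$. For every algorithm, there are an instance satisfying Assumptions \ref{ass:lin} and \ref{ass:obl} and a policy $\pi^*$ such that $\E\,\Reg(\pi^*)\ge\sqrt{rdK}/32$.
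\end{lemma}

\textbf{Proof.} We use Assouad's method. It is enough to treat $H=1$, since steps with zero loss can be appended. Let $g=\lfloor(d-1)/r\rfloor$, so that $rg\ge d/4$, and let the state be uniform on $\{1,\dots,g\}$. Identify the actions with $\{-1,1\}^r$, with repetitions if $A>2^r$. The feature vector consists of the intercept and $g$ blocks of length $r$, padded with zeros. Block $s$ of $\phi(s,a)$ equals $a$, and the other blocks are zero.

\medskip
For $\theta\in\{-1,1\}^{g\times r}$, let the loss in every episode be Bernoulli with mean $\frac12-\epsilon\sum_l\theta_{s,l}a_l$, where $\epsilon=\sqrt{g/K}/8$. This mean lies in $[3/8,5/8]$ because $r^2g\le d^2\le K$. Changing one coordinate $\theta_{s,l}$ changes the mean by $2\epsilon$ in state $s$ only. The Kullback--Leibler divergence between the two laws of the history is therefore at most $(K/g)(2\epsilon)^2\cdot64/15\le1/2$. By Pinsker's inequality, their total variation distance is at most $1/2$.

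\medskip
Now draw $\theta$ uniformly. In each episode and each state $s$, the learner chooses $a_l\ne\theta_{s,l}$ with probability at least $1/4$. Each such error costs $2\epsilon$ relative to the policy that plays $\theta_s$ in state $s$. The average regret is thus at least $Kr\epsilon/2=r\sqrt{gK}/16\ge\sqrt{rdK}/32$.
\hfill$\square$

\end{document}
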